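# Exponential mixing for the weakly damped KdV equation with degenerate white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic Korteweg–de Vries equation with white-in-time forcing and arbitrarily weak damping is exponentially mixing in $L^2$, with a Wasserstein spectral gap. Two forced Fourier modes suffice for every smooth deterministic force. Without a deterministic force, a single Brownian motion suffices, and its spatial profile may be $\sin x$ or a bump supported in any prescribed interval. The proof combines nonlinear smoothing with a Lipschitz estimate at the scaling-critical exponent.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $H^s$ be the Sobolev space of real mean-zero functions, with $\|u\|_s^2=\sum_{k\ne0}|k|^{2s}|u_k|^2$. Write $H=H^0$, $\|\cdot\|=\|\cdot\|_0$ and $H^\infty=\bigcap_s H^s$. We study

$$du+(u_{xxx}+uu_x+\gamma u)\,dt=f\,dt+dW,\qquad W=\sum_j g_j\beta_j .\tag{1}$$

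Here $\gamma>0$, $f\in H^\infty$, the $\beta_j$ are finitely or countably many independent Brownian motions, and $\sum_j\|g_j\|_s^2<\infty$ for all $s$. Put $G=\operatorname{span}\{g_j\}$, and let $P_t(u,\cdot)$ be the transition probabilities on $H$.

### Previous results

- Glatt-Holtz, Martinez and Richards [GMR] proved that (1) has a unique invariant measure on $H^m$, $m\ge2$, if $G$ contains all modes up to a large $N$ depending on $\gamma$, $f$ and the noise. They proved exponential mixing when $\gamma$ is large.
- Chen, Xiang, Zhang and Zhao [CXZZ] proved exponential mixing in $L^2$ for every $\gamma>0$ when white noise is replaced by a bounded localized noise with sufficiently many active modes. They write (August 2026): "Whether exponential mixing holds true for white-in-time forced Schrödinger and KdV equations with arbitrary damping remains open."
- For other weakly damped equations with degenerate white noise, Liu and Lu [LL] obtained a spectral gap for the cubic wave equation. Liu, Lu and Shi [LLS] obtained polynomial mixing for the cubic Schrödinger equation on $\mathbb T^3$.

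We settle the KdV case of the question in [CXZZ]. We also remove the requirement that many modes be forced. The Schrödinger case is not treated.

### The result

For $g\in H^\infty$ put $\Gamma=(g',gg''):\mathbb T\to\mathbb R^2$. Call $g$ **admissible** if there is an open interval $I$ on which $gg'g''$ does not vanish and one of the following holds:

- (a) $\Gamma^{-1}(\Gamma(I))=I$;
- (b) $g$ is odd about some point, the reflection $I^*$ of $I$ in that point is disjoint from $I$, and $\Gamma^{-1}(\Gamma(I))=I\cup I^*$.

Every real-analytic $g\in H^\infty$ of minimal period $2\pi$ is admissible. So are generic smooth functions, and suitable functions supported in any given interval (Section 8).

For a continuous cost $\rho\ge0$, let $\mathcal W_\rho(\nu,\nu')$ be the infimum of $\int\rho$ over all couplings of $\nu$ and $\nu'$.

**Theorem.** *Let $\gamma>0$ be arbitrary, and assume one of the following:*

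- **(A)** *$\cos x,\sin x\in G$, and $f\in H^\infty$ is arbitrary;*
- **(B)** *$G$ contains an admissible function, and $f\in G$ (for example $f=0$).*

*Then (1) has a unique invariant probability measure $\mu$ on $H$, and $\mu(H^\infty)=1$. There are $C,c>0$ such that*

$$\Big|\mathbb E\,\varphi(u(t))-\int\varphi\,d\mu\Big|\le C(1+\|u_0\|^2)\,e^{-ct}\,\big(\|\varphi\|_\infty+\operatorname{Lip}\varphi\big)\tag{2}$$

*for all $u_0\in H$, $t\ge0$ and bounded Lipschitz $\varphi:H\to\mathbb R$.*

*Moreover, there are $T>0$ and $\varkappa<1$ such that*

$$\mathcal W_\rho(\nu P_T,\nu'P_T)\le\varkappa\,\mathcal W_\rho(\nu,\nu')\tag{3}$$

*for all probability measures $\nu,\nu'$. Here, with $V(u)=e^{\eta\|u\|^2}$ and suitable $a,\eta,\beta,C_*>0$,*

$$\rho(u,v)^2=\min\{1,\;C_*\|u-v\|^aV(u)V(v)\}\,\big(1+\beta V(u)+\beta V(v)\big).$$

For example, the theorem covers $du+(u_{xxx}+uu_x+\gamma u)dt=\sigma\sin x\,d\beta$ for all $\gamma,\sigma>0$. To my knowledge, even uniqueness of $\mu$ is new for such degenerate noise.

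### Method

The starting point is the idea used by Başakoğlu [B] for the Davey–Stewartson attractor, following Erdoğan and Tzirakis [ET]. The nonlinear part of a weakly damped dispersive flow is smoother than the data, so the flow is a linear contraction plus a compact map. We apply this to solutions and to their differences, and cancel the compact part of a difference by shifting the noise. This cancellation principle appears in [CXZ, CXZZ, LL, LLS].

Two further ingredients are needed.

First, $\|u\|$ has only Gaussian tails. To obtain an exponential rate we therefore need the Lipschitz constant of the flow on $\{\|u\|\le R\}$ to be at most $e^{CR^2}$. Iterating the usual local theory gives a higher power of $R$, and the resulting bound has no finite moments. We reach the exponent $2$, which is the one dictated by scaling, through an infinite normal form (Lemma 2 and Proposition 3).

Second, we prove a hypoellipticity statement for a single noise profile (Proposition 5). Complete integrability plays no role in either ingredient.

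### Results used without proof

Besides standard stochastic calculus and the measurable choice of optimal couplings [V, Cor. 5.22], we use the following facts.

**(F1)** For $u_0\in H^\infty$, equation (1) has a unique global adapted solution, and it is continuous in every $H^s$ [GMR, Appendix].

**(F2)** Let $a(t,x)$ be continuous in $t$ with values in every Sobolev space on $\mathbb T$ or on $\mathbb R$. Then $r_t+r_{xxx}+(ar)_x\pm\gamma r=0$ and its adjoint are well posed in both time directions in every Sobolev space. On $\mathbb R$, solutions in $C_tH^s$ belong to $L^2_tH^{s+1}_{\rm loc}$. These are the standard energy estimate and Kato's smoothing estimate [K], applied to $\langle\partial_x\rangle^sr$.

**(F3)** Suppose $r\in L^2_tH^3_{\rm loc}$ solves $r_t+r_{xxx}+a_1r_x+a_0r=0$ on $(0,1)\times\mathbb R$, with bounded coefficients. If $r$ vanishes on $(0,1)\times I$ for an open interval $I$, then $r=0$ (Saut–Scheurer [SS]).

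Throughout, $A_0=-\partial_x^3$, $A=A_0-\gamma$ and $Q(u,v)=-\frac12\partial_x(uv)$.

## 2. Two normal forms

We construct maps $\Psi$ and $N$ such that

$$D\Psi(u)\,[A_0u+Q(u,u)]=A_0\Psi(u)+N(u),\qquad u\in H^\infty.\tag{4}$$

The two-step version is due to Babin, Ilyin and Titi [BIT]. Infinite iteration was introduced by Guo, Kwon and Oh [GKO]. Normal forms are combined with Itô's formula for stochastic KdV in [GOSW].

A *history* $\mathfrak h$ of length $j\ge0$ with root $k\ne0$ is built from the list $(k)$ in $j$ steps. At step $i$ we choose one of the $i$ entries, call it $n_i$, and replace it by an ordered pair of nonzero integers $n_i',n_i''$ with sum $n_i$. The chosen positions form the *shape*, so there are $j!$ shapes. The final entries are the *leaves*. A history is determined by its shape and its leaves. Put

$$\phi_i=3n_in_i'n_i'',\qquad \Phi_j=\phi_1+\dots+\phi_j=k^3-\sum_{\text{leaves}}n^3,\qquad u_{\mathfrak h}=\prod_{\text{leaves}}u_n .$$

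A stopping rule declares some histories *live*. Histories of length $0$ are live. A live history of length $j\ge1$ must have $\Phi_j\ne0$ and a live parent $\mathfrak h^-$. A history is *terminal* if it is not live but its parent is. Define

$$c_{\mathfrak h}=\prod_{i\le j}\frac{-n_i}{2\Phi_i},\qquad \Psi(u)_k=\sum_{\text{live}}c_{\mathfrak h}u_{\mathfrak h},\qquad N(u)_k=\sum_{\text{terminal}}\frac{-\mathrm i\,n_j}{2}\,c_{\mathfrak h^-}u_{\mathfrak h}.$$

Our rules are invariant under changing all signs, so $\Psi$ and $N$ preserve real-valuedness.

Along $u_t=A_0u+Q(u,u)$ we have

$$(\partial_t-\mathrm ik^3)u_{\mathfrak h}=-\mathrm i\Phi_ju_{\mathfrak h}+\sum_{\mathfrak g^-=\mathfrak h}\frac{-\mathrm i\,n_{j+1}}2u_{\mathfrak g}.$$

Multiply by $c_{\mathfrak h}$ and sum over live histories. The live terms cancel, and (4) follows. The bounds on $\Psi$ below hold with absolute values on all coefficients, which justifies the rearrangement for smooth $u$.

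**Lemma 1 (smoothing).** *Identity (4) holds with $\Psi=\mathrm{Id}+B$ and $N$, where $B$ and $N$ are bounded polynomial maps $H^s\to H^{s+1/4}$ for every $s\ge0$.*

*Proof.* Declare live all histories of length $1$, and those of length $2$ with $\Phi_2\neq0$. The quadratic part of $B$ has coefficient $-1/(6k_1k_2)$. For three leaves put
$$a=k_2+k_3,\qquad b=k_1+k_3,\qquad c=k_1+k_2 .$$
Then $\Phi_2=3abc$, and the cubic part of $B$ has coefficient $1/(18k_1abc)$ on $\{abc\ne0\}$. On this set $|k|\le2|abc|$ and $|k|\le2|k_1a|$. Both coefficients remain square summable after multiplication by $|k|^{1/4}$.

The cubic part of $N$ is

$$\frac{\mathrm i}6\sum_{a\ne0,\ bc=0}\frac{u_{k_1}u_{k_2}u_{k_3}}{k_1}=-\frac{\mathrm i}{6k}|u_k|^2u_k,$$

because $\sum_n|u_n|^2/n=0$.

In the quartic part, one input $u_{k_l}$ of the cubic part of $B$ is replaced by $Q(v,w)_{k_l}$, whose modulus is at most $|k_l|\|v\|\|w\|$. Since $k_2=c-k_1$ and $k_3=b-k_1$, the remaining kernel is bounded by

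$$\frac{|k_l|}{|k_1abc|}\le\frac1{|abc|}+\frac1{|k_1ab|}+\frac1{|k_1ac|}.$$

Each of the triples $(a,b,c)$, $(k_1,a,b)$, $(k_1,a,c)$ determines $(k_1,k_2,k_3)$. So this kernel is also square summable after multiplication by $|k|^{1/4}$.

Cauchy–Schwarz gives the case $s=0$. The general case follows from $|k|^s\lesssim\prod_{\text{leaves}}|n|^s$. ∎

**Lemma 2 (critical normal form).** *There are absolute constants $c_0,C>0$ with the following property. For every $\Lambda\ge1$, identity (4) holds with smooth maps $\Psi_\Lambda,N_\Lambda:H\to H$ that satisfy, on $\{\|u\|\le c_0\Lambda^{1/2}\}$,*

$$\|D\Psi_\Lambda-\mathrm{Id}\|\le\tfrac12,\qquad\|D^2\Psi_\Lambda\|\le C\Lambda^{-1/2},\qquad\|D^3\Psi_\Lambda\|\le C\Lambda^{-1},\qquad\|DN_\Lambda\|\le C\Lambda .$$

*Proof.* Put $m_i=1+|\Phi_i|/\Lambda$, so $m_0=1$. Declare a history of length $i$ with a live parent to be live if

$$|\Phi_i|>L_i:=2^i\Lambda\,m_{i-1}^{1/2}.$$

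In that case $\Lambda m_i\le2|\Phi_i|$.

*Step 1: counting.* Let $S(n,y,M)$ be $n^2$ times the number of splittings $n=n'+n''$ with $|y+3nn'n''|\le M$. We claim

$$S\lesssim|y|+M,\tag{5}$$

$$S\lesssim\big(M(|y|+M)\big)^{1/2}+n^2\,\mathbf 1_{\{n^2\le|y|+M\}}.\tag{6}$$

Since $\max(|n'|,|n''|)\ge|n|/2$, every such splitting has $1\le\min(|n'|,|n''|)\le(|y|+M)/n^2$. This gives (5), and shows that $S=0$ unless $n^2\le|y|+M$.

For (6), put $x=n'-n/2$. Then $n'n''=n^2/4-x^2$, so $x^2$ lies in an interval of length $O(M/|n|)$. There are $O(1+M/n^2)$ solutions with $|x|\ge|n|/4$. There are $O(1+(M/|n|)^{1/2})$ other solutions, and they occur only if $|n|^3\lesssim|y|+M$. This proves (6).

*Step 2: a live step.* Fix a shape and the first $i-1$ steps. Write $n=n_i$, $y=\Phi_{i-1}$ and $m=m_{i-1}$, so $|y|\le\Lambda m$. Let $\sum'$ run over the live choices at step $i$. Decomposing $|\Phi_i|$ dyadically and using (5), we get

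$$\sum{}'\frac{n^2}{\Phi_i^2}m_i^{3/4}\lesssim\Lambda^{-3/4}\big(\Lambda mL_i^{-5/4}+L_i^{-1/4}\big)\lesssim\Lambda^{-1}2^{-i/4}m^{3/4}.\tag{7}$$

*Step 3: a live step followed by a terminal step.* We claim

$$\sum{}'\frac{n^2}{\Phi_i^2}\,S(n_{i+1},\Phi_i,L_{i+1})\lesssim2^im^{3/4}.\tag{8}$$

We have $|\Phi_i|+L_{i+1}\le2^{i+3}|\Phi_i|$. Hence (6) gives

$$S(n_{i+1},\Phi_i,L_{i+1})\lesssim2^i\Lambda m_i^{3/4}+n_{i+1}^2\mathbf 1_{\{n_{i+1}^2\le2^{i+3}|\Phi_i|\}}.$$

The first term is handled by (7). For the second there are three cases.

- The terms with $|\Phi_i|\le2|y|$ contribute at most $C2^iS(n,y,2|y|)/L_i\lesssim m^{1/2}$.
- Suppose $|\Phi_i|>2|y|$, and the shape splits next one of the two entries created at step $i$. Then $|\Phi_i|\asymp|\phi_i|$, and the contribution is at most $C\sum\big((n_i')^{-2}+(n_i'')^{-2}\big)\lesssim1$.
- Suppose $|\Phi_i|>2|y|$, and the shape splits next an older entry. Then $n_{i+1}$ is fixed. By (5), the contribution is at most $C\sum n_{i+1}^2/M\lesssim2^i$, where $M$ runs over dyadic numbers with $M\gtrsim2^{-i}n_{i+1}^2$.

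This proves (8).

*Step 4: summation.* For a fixed shape, Cauchy–Schwarz bounds the multilinear norm on $H$ by the supremum over $k$ of the $\ell^2$ norm of the coefficients. Sum the squared coefficients from the last step backwards.

For live histories of length $j$, (7) gives the bound $C^j\Lambda^{-j}2^{-j(j+1)/8}$. For terminal histories of length $j+1$, (8) and then (7) give $C^{j+1}\Lambda^{1-j}2^{-j(j-1)/8}$. When $j=0$, this last bound is (5).

Thus the part of $\Psi_\Lambda$ of degree $j+1$ has multilinear norm at most $a_j\Lambda^{-j/2}$, and the part of $N_\Lambda$ of degree $j+2$ has norm at most $a_j\Lambda^{(1-j)/2}$, where

$$a_j=C^{j+1}(j+1)!\,2^{-j(j-1)/16}.$$

The $a_j$ decay faster than any exponential. Differentiate term by term and choose $c_0$ small. ∎

For either normal form, Itô's formula and (4) show that smooth solutions of (1) satisfy

$$d\Psi(u)=\big(A\Psi(u)+F(u)\big)dt+D\Psi(u)\,dW,\tag{9}$$

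where

$$F(u)=N(u)+\gamma\big(\Psi(u)-D\Psi(u)u\big)+D\Psi(u)f+\tfrac12\sum_jD^2\Psi(u)(g_j,g_j).$$

## 3. A priori estimates

We also consider (1) with an additional drift $h$, where $h$ is a deterministic $G$-valued step function and $|h|_\infty:=\sup_t\|h(t)\|\le1$. Its solution is a Cameron–Martin shift of the solution of (1). Equation (9) then has the extra term $D\Psi(u)h\,dt$.

With or without $h$,

$$d\|u\|^2\le\big(-\tfrac32\gamma\|u\|^2+C\big)dt+2\langle u,dW\rangle,$$

and the martingale has quadratic variation at most $C\int\|u\|^2dt$. Apply the exponential martingale inequality, once with the weight $e^{-\gamma(t-\cdot)}$ and once without it. This gives, uniformly in $t$, $r\geq 0$ and $u_0$,

$$\mathbb P\big(\|u(t)\|^2>e^{-\gamma t}\|u_0\|^2+r\big)+\mathbb P\Big(\sup_{[0,1]}\|u\|^2>\|u_0\|^2+r\Big)\le Ce^{-cr}.\tag{10}$$

Write $M(u,v)=\|u\|^2+\|v\|^2$.

**Proposition 3.** *There are $\alpha\in(0,\frac14)$ and $C_1$ such that, if $u$ solves (1) and $v$ solves (1) with the additional drift $h$, then*

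$$\mathbb E\sup_{[0,1]}\|u-v\|^{2\alpha}\le e^{2C_1(1+M(u_0,v_0))}\big(\|u_0-v_0\|+|h|_\infty\big)^{2\alpha}.\tag{11}$$

*Proof.* Take smooth data, and put $\varepsilon=\|u_0-v_0\|+|h|_\infty$. Let $\Lambda\ge1$ satisfy $\|u_0\|,\|v_0\|<c_0\Lambda^{1/2}$. Let $\tau$ be the first time at which $\|u\|$ or $\|v\|$ reaches $c_0\Lambda^{1/2}$.

Up to time $\tau$, the norm of $z=\Psi_\Lambda(v)-\Psi_\Lambda(u)$ is comparable to $\|v-u\|$. By (9) and Lemma 2, $e^{-tA_0}z$ is an $H$-valued Itô process. Its drift is bounded by $C\Lambda\|z\|+C|h|_\infty$, and its diffusion coefficient has Hilbert–Schmidt norm at most $C\|z\|$. Itô's formula for $\|z\|^2$, followed by the inequalities of Gronwall and Doob, gives

$$\mathbb E\sup_{t\le1\wedge\tau}\|u-v\|^2\le e^{C\Lambda}\varepsilon^2 .$$

Let $M^*=\sup_{[0,1]}M(u,v)$. By (10), $\mathbb P(M^*\ge l-1)\le Ce^{cM(u_0,v_0)-cl}$ for some $c>0$. On $\{l-1\le M^*<l\}$ use $\Lambda=l/c_0^2$. Hölder's inequality bounds the left side of (11) by

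$$\sum_{l\ge1}\big(e^{Cl}\varepsilon^2\big)^{\alpha}\big(Ce^{cM(u_0,v_0)-cl}\big)^{1-\alpha}.$$

For small $\alpha$ this series converges, and (11) follows. ∎

The same argument works on any bounded time interval. Hence smooth solutions converge in probability in $C([0,T];H)$ whenever their data converge in $H$. This defines the solution for $u_0\in H$ and makes $P_t$ a Feller semigroup on $H$. Estimates (10) and (11) pass to the limit.

So does the mild form of (9) for the normal form of Lemma 1. It reads

$$u(t)=e^{tA}\Psi(u_0)+\mathcal Tu(t),\tag{12}$$

where

$$\mathcal Ty(t)=-B(y(t))+\int_0^te^{(t-r)A}F(y)\,dr+\int_0^te^{(t-r)A}D\Psi(y)\,dW .$$

**Lemma 4 (asymptotic smoothing).** *For every $\varepsilon>0$ there is a set $K\subset H^\infty$, compact in $H$, with the following property. For every $\delta>0$ there are $C,c>0$ such that, for all $u_0\in H$ and $t\ge0$,*

$$\mathbb P\big(\operatorname{dist}(u(t),K)>\delta\big)\le\varepsilon+Ce^{-ct}(1+\|u_0\|)^C.$$

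*Proof.* Write $\mathcal E(t)$ for any bound of the form $Ce^{-ct}(1+\|u_0\|)^C$. Say that an adapted process $y$ has *class $s$* if, for every $p<\infty$,

$$\|y(t)\|_{L^p(\Omega;H^s)}\le C+\mathcal E(t),\qquad\|u(t)-y(t)\|_{L^p(\Omega;H)}\le\mathcal E(t).$$

The constants may depend on $s$ and $p$, but not on $u_0$ or $t$.

By (10), $u$ has class $0$. If $y$ has class $s$, then $\mathcal Ty$ has class $s+\frac14$. The first bound follows from Lemma 1, from $\|e^{tA}\|=e^{-\gamma t}$, and from the inequalities of Hölder and Burkholder. The second follows in the same way from
$$u-\mathcal Ty=e^{tA}\Psi(u_0)+\mathcal Tu-\mathcal Ty.$$

So for each integer $s\ge1$ there is a process $y_s$ of class $s$, with $\mathbb E\|y_s(t)\|_s\le C_s+\mathcal E(t)$. Let $K_s$ be the closed ball of radius $2^sC_s/\varepsilon$ in $H^s$, and put $K=\bigcap_sK_s$. By compactness there is an $S$ such that any point within $1/S$ of each of $K_1,\dots,K_S$ is within $\delta$ of $K$. Now apply Markov's inequality to $\|y_s\|_s$ and $\|u-y_s\|$ for $s\le S$. ∎

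## 4. The noise reaches a dense set of directions

Fix $u_0\in H^\infty$, with solution $u$. Let $J_{r,t}$ be the propagator of $w_t=Aw-(uw)_x$, defined pathwise by (F2). Put

$$Lh=\int_0^1J_{r,1}h(r)\,dr .$$

Let $\mathcal D$ be the countable set of finite sums $\sum_jh_j(t)g_j$, where the $h_j$ are step functions with rational values and breakpoints.

**Proposition 5.** *Under (A) or (B), $L\mathcal D$ is almost surely dense in $H$.*

*Proof.* *Step 1: a pathwise principle.* We use quadratic variation, as in Mattingly and Pardoux [MP]. Along dyadic partitions of $[0,1]$, the following hold almost surely for every $j$:

- $\sum_{t_i<t}\Delta_iW\,\Delta_i\beta_j\to tg_j$ in $H^6$ for all dyadic $t$;
- the sums $\sum_i(\|\Delta_iW\|_6^2+|\Delta_i\beta_j|^2)$ are bounded.

Also $u-W\in C^1([0,1];H^6)$ almost surely. Fix such a sample path.

For any $C^1$ function $\mathcal F:[0,1]\times H^6\to\mathbb R$, which may depend on the path, Taylor's formula gives

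$$\sum_{t_i<t}\Delta_i\big[\mathcal F(\cdot,u)\big]\,\Delta_i\beta_j\longrightarrow\int_0^tD_u\mathcal F(r,u(r))g_j\,dr .$$

Consequently,

$$\mathcal F(t,u(t))\equiv0\quad\Longrightarrow\quad D_u\mathcal F(t,u(t))g\equiv0\quad\text{for all }g\in G.\tag{13}$$

*Step 2: three algebraic rules.* The closure of $L\mathcal D$ is a linear subspace. Let $\varphi\in H$ be orthogonal to it, and put $q(t)=\partial_xJ_{t,1}^*\varphi$. Then $q\in C_tH^{-1}\cap C^1_tH^{-4}$, and

$$q_t+q_{xxx}+(uq)_x=\gamma q.\tag{14}$$

It suffices to show that $q=0$. For functions in $C^\infty(\mathbb T)$, not necessarily of mean zero, define

$$\mathcal A=\{a:\langle q(t),a\rangle\equiv0\},\qquad\mathcal S=\{(b,c):\langle q(t),b+u(t)c\rangle\equiv0\}.$$

The space $\mathcal A$ is closed in $C^\infty$ and contains the primitives of all elements of $G$. For $g\in G$ we claim:

- **(R1)** If $a\in\mathcal A$, then $(a''',a')\in\mathcal S$.
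- **(R2)** If $(b,c)\in\mathcal S$, then $gc\in\mathcal A$.
- **(R3)** If $(b,c)\in\mathcal S$, then $\big(gb'+3(g'c')'+gc''',\;2gc'\big)\in\mathcal S$.

Rule (R1) follows from (14), and (R2) follows from (13).

For (R3), note that $W(t)c\in\mathcal A$ for each $t$, by (R2) and closedness. Thus $\langle q,b+(u-W)c\rangle\equiv0$, and this identity can be differentiated in time. The terms containing $W$ vanish by (R1), applied to $W(t)c$ with $t$ frozen. What remains is

$$\big\langle q,\;b'''+ub'+3(u'c')'+uc'''+u^2c'-\gamma uc+fc\big\rangle\equiv0 .$$

Apply (13) and use $gc\in\mathcal A$. This proves (R3).

*Step 3: case (A).* By (R1) and (R2), the space $\partial_x\mathcal A$ is invariant under $\psi\mapsto(g\psi)'$ for $g\in G$. Its complexification contains $e^{\pm\mathrm ix}$, and hence every $e^{\mathrm ikx}$ with $k\ne0$. So $q=0$.

*Step 4: in case (B), $q$ vanishes on an interval.* Let $g\in G$ be admissible, and let $\mathcal C$ be the space of second components of $\mathcal S$. By the three rules, $\mathcal C$ contains $\partial_x\mathcal A$ and is invariant under $c\mapsto(gc)'$ and $c\mapsto gc'$.

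The difference of these two operators is multiplication by $g'$. The commutator of $g\partial_x$ with $g'$ is multiplication by $gg''$. So $\mathcal C$ is invariant under multiplication by polynomials in $\Gamma$. By (R2) and polynomial approximation,

$$a\in\mathcal A,\quad P\in C^\infty(\mathbb R^2)\quad\Longrightarrow\quad g\,P(\Gamma)\,a'\in\mathcal A.\tag{15}$$

In case (a), every $\psi\in C_c^\infty(I)$ has the form $P(\Gamma)$. In case (b), its even extension does. To see this, write $\psi$ on $I$ as a smooth function of $g'$. Then multiply by a cutoff in $\mathbb R^2$ that equals $1$ on $\Gamma(\operatorname{supp}\psi)$ and vanishes on the disjoint compact set $\Gamma(\mathbb T\setminus\Gamma^{-1}(\Gamma(I)))$.

Take $a'=g$ in (15). In case (a) we obtain $C_c^\infty(I)\subset\mathcal A$. In case (b) we obtain that $\mathcal A$ contains all even functions in $C_c^\infty(I\cup I^*)$.

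In case (b) we must still break the symmetry. Choose a nonzero even $a\in C_c^\infty(I\cup I^*)$ with $\int_Iga''=0$. Then $ga''=a_1'$ for an even $a_1\in C_c^\infty(I\cup I^*)$. Apply (R3) to $(a''',a')$ and subtract $2(a_1''',a_1')$. The second component cancels, and we get

$$g''a''-g'a'''\in\mathcal A.$$

This function is odd. Its restriction to $I$ is $e=-(g')^2(a''/g')'$, a nonzero element of $C_c^\infty(I)$. Adding the even extension of $e$ shows that $e\in\mathcal A$. Now (15), applied to $e$, gives $C_c^\infty(I')\subset\mathcal A$ for any interval $I'\subset I$ on which $e'\ne0$.

*Step 5: unique continuation.* In both cases $q$ vanishes on $[0,1]\times I'$ for some open interval $I'$. Cut the circle inside $I'$. Then $q$ becomes a compactly supported solution of (14) on $\mathbb R$, with $u$ replaced by a compactly supported smooth extension.

If $q\in C_tH^s(\mathbb R)$, then (F2) gives $q(t_0)\in H^{s+1}(\mathbb R)$ for some $t_0$, and therefore $q\in C_tH^{s+1}(\mathbb R)$. So $q$ is smooth in $x$, and (F3) gives $q=0$. ∎

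## 5. Contraction near smooth states

Let $\mathcal W_\alpha$ be the transport cost for $\|u-v\|^\alpha$, and put $\kappa=\gamma\alpha/2$. By (11), for all $u,v\in H$,

$$\mathcal W_\alpha\big(P_1(u,\cdot),P_1(v,\cdot)\big)\le e^{C_1(1+M(u,v))}\|u-v\|^\alpha.\tag{16}$$

**Proposition 6.** *Let $K\subset H^\infty$ be compact in $H$. There is $\delta>0$ such that, if $\operatorname{dist}(u,K)\le\delta$ and $\|u-v\|\le\delta$, then*

$$\mathcal W_\alpha\big(P_1(u,\cdot),P_1(v,\cdot)\big)\le e^{-\kappa}\|u-v\|^\alpha .$$

*Proof.* Suppose not. Then the inequality fails along a sequence $(u_0^n,v_0^n)$ with

$$u_0^n\to u_0\in K,\qquad v_0^n=u_0^n+\varepsilon_n\xi_n,\qquad\varepsilon_n\downarrow0,\qquad\|\xi_n\|=1,\qquad\xi_n\rightharpoonup\xi .$$

Let $u^n$, $v^n$ and $u$ be the corresponding solutions.

*Step 1: the limit of the differences.* Fix $h\in\mathcal D$. Let $v^{n,h}$ be the solution from $v_0^n$ with additional drift $\varepsilon_nh$, and put $w^{n,h}=(v^{n,h}-u^n)/\varepsilon_n$. With $X_h=J_{0,1}\xi+Lh$, we claim

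$$\mathbb E\,\big\|w^{n,h}(1)-e^{A}(\xi_n-\xi)-X_h\big\|^\alpha\to0.\tag{17}$$

By (11), $\mathbb E\sup_{[0,1]}\|w^{n,h}\|^{2\alpha}$ is bounded. Also by (11), $\bar u^n=(u^n+v^{n,h})/2$ tends to $u$ in probability in $C([0,1];H)$.

Subtract the identities (12) for $v^{n,h}$ and $u^n$, including the extra drift term. Lemma 1 shows that $w^{n,h}(1)-e^A\xi_n$ is bounded in probability in $H^{1/4}$. For the stochastic integral, this holds because its quadratic variation in $H^{1/4}$ is bounded in probability.

Next, $w=w^{n,h}$ solves $w_t=Aw-(\bar u^nw)_x+h$. Hence, for $\varphi\in H^\infty$,

$$\langle w(1),\varphi\rangle=\langle J_{0,1}\xi_n+Lh,\varphi\rangle+\int_0^1\big\langle(\bar u^n-u)w,\;\partial_xJ_{t,1}^*\varphi\big\rangle dt .$$

The integral tends to $0$ in probability. So each Fourier coefficient of $w^{n,h}(1)-e^A\xi_n$ converges in probability to that of $X_h-e^A\xi$. The $H^{1/4}$ bound upgrades this to convergence in probability in $H$. The bound on the moments of order $2\alpha$ then gives $\mathbb E\|X_h\|^{2\alpha}<\infty$ and (17).

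*Step 2: choosing the shifts.* Fix $\sigma>0$ with $e^{-\gamma\alpha}+\sigma<e^{-\kappa}$. By Proposition 5 and dominated convergence, there are $h_1,\dots,h_m\in\mathcal D$ with $\mathbb E\min_i\|X_{h_i}\|^\alpha<\sigma$.

Approximate the indicators of the minimizing index by functions $\chi_i\ge0$ with $\sum_i\chi_i=1$, each a Lipschitz function of finitely many values $\beta_j(t_l)$. We can arrange that

$$\sum_i\mathbb E\,\chi_i\|X_{h_i}\|^\alpha<\sigma .$$

*Step 3: the coupling.* Let $\tau_i$ be the shift of Wiener space that adds $\varepsilon_n\int_0^th_i$ to $W$. Then $v^n\circ\tau_i=v^{n,h_i}$. Let $R_i$ be the Cameron–Martin density, so that $\mathbb E[R_i\,(Y\circ\tau_i)]=\mathbb EY$ for bounded $Y$. Put

$$\vartheta_i=\min\{\chi_i,\;R_i\,(\chi_i\circ\tau_i)\}.$$

Let $\pi$ be the sum over $i$ of the images of $\vartheta_i\,d\mathbb P$ under $(u^n(1),v^{n,h_i}(1))$. Its marginals are dominated by $P_1(u_0^n,\cdot)$ and $P_1(v_0^n,\cdot)$. Its missing mass is at most

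$$\sum_i\mathbb E|\chi_i-R_i\,(\chi_i\circ\tau_i)|=O(\varepsilon_n).$$

Complete $\pi$ to a coupling by adding the normalized product of the two remainders. By Cauchy–Schwarz and (10), the added part costs $O(\varepsilon_n^{1/2})=o(\varepsilon_n^\alpha)$.

Since $\|\xi_n-\xi\|^2\to1-\|\xi\|^2\le1$, (17) gives

$$\limsup_n\varepsilon_n^{-\alpha}\,\mathcal W_\alpha\big(P_1(u_0^n,\cdot),P_1(v_0^n,\cdot)\big)\le e^{-\gamma\alpha}+\sigma<e^{-\kappa}.$$

This is a contradiction. ∎

## 6. Irreducibility

Let $B_\varepsilon$ be the open ball of radius $\varepsilon$ about $0$ in $H$.

**Lemma 7.** *For all $R,\varepsilon>0$ and every sufficiently large $T$, we have $\inf_{\|u\|\le R}P_T(u,B_\varepsilon)>0$.*

*Proof.* Let $\bar u$ be a smooth deterministic path and let $h\in G$. Put

$$e=\bar u_t-A\bar u-Q(\bar u,\bar u)-f-h,\qquad Z=W-th,\qquad r=u-\bar u-Z .$$

For smooth solutions, as long as $\|Z\|_3\le1$, the energy estimate gives

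$$\tfrac d{dt}\|r\|\le\big(-\gamma+\|\bar u_x\|_{L^\infty}+C\|Z\|_3\big)\|r\|+\|e\|+C_{\bar u}\|Z\|_3.\tag{18}$$

On any bounded time interval, $\sup\|Z\|_3$ is arbitrarily small with positive probability.

In case (B), take $\bar u=0$ and $h=-f$. Then (18) proves the lemma for smooth data, and approximation gives it for all data.

In case (A) we use the saturation method of Agrachev and Sarychev [AS]. Let $E$ be the set of $\varphi\in H^\infty$ with the following property: for all $u\in H^\infty$, $s\ge0$ and $\sigma>0$, there is $t\in(0,\sigma)$ with $P_t(u,\,u+s\varphi+B_\sigma)>0$.

Such moves can be concatenated. Indeed, an open set charged by $P_t(u,\cdot)$ contains a smooth point of the support of this measure, and $P_{t'}(\cdot,O)$ is lower semicontinuous for open $O$. In particular, $E$ is a convex cone.

Apply (18) on $[0,\tau]$, with $\tau$ small, in two ways.

- For $\varphi\in G$, take $\bar u=u+(t/\tau)\varphi$ and $h=\varphi/\tau$. Then $e=O(1)$. Hence $G\subset E$.
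- If $\pm\varphi\in E$, take $\bar u=u+\tau^{-1/2}\varphi+(t/\tau)Q(\varphi,\varphi)$ and $h=0$. Then $e$ and $\bar u_x$ are $O(\tau^{-1/2})$. Precede this move by adding $\tau^{-1/2}\varphi$, and follow it by subtracting $\tau^{-1/2}\varphi$. Hence $Q(\varphi,\varphi)\in E$.

Suppose $E$ contains the space $\Pi_n$ of mean-zero trigonometric polynomials of degree at most $n$. For $\varphi\in\Pi_n$, the translates of $Q(\varphi,\varphi)$ by multiples of $2\pi/(2n+1)$ lie in $E$ and sum to zero. So $\pm Q(\varphi,\varphi)\in E$, and polarization gives $\Pi_{2n}\subset E$.

Since $\Pi_1\subset G$, the cone $E$ contains every $\Pi_n$. Thus every smooth state reaches $B_{\varepsilon/2}$ with positive probability, in an arbitrarily short time.

Because $\mathbb E\|u(t)\|^2\le\|u_0\|^2+Ct$, there is $\tau\in(0,1)$ such that $P_t(v,B_\varepsilon)>0$ for all $v\in B_{\varepsilon/2}$ and $t\le\tau$. Run freely until time $1-\tau$, move into $B_{\varepsilon/2}$, and wait. This shows that $P_1(u,B_\varepsilon)>0$ for every $u\in H^\infty$.

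Take $K$ from Lemma 4 with parameter $\frac14$. By lower semicontinuity, $P_1(\cdot,B_\varepsilon)$ is bounded below on a $\delta$-neighbourhood of $K$. For large $T$, every solution with $\|u_0\|\le R$ lies in this neighbourhood at time $T-1$ with probability at least $\frac12$. ∎

## 7. Proof of the theorem

### Step 1: a coupled chain

Take $K$ from Lemma 4, with a parameter $\varepsilon$ fixed below, and take $\delta$ from Proposition 6. Call $(u,v)$ *good* if $\operatorname{dist}(u,K)\le\delta$ and $\|u-v\|\le\delta$. Put $\lambda=-\kappa$ on good pairs and $\lambda=C_1(1+M)$ on the others.

Let $(u_j,v_j)$ be the Markov chain whose steps are $\mathcal W_\alpha$-optimal couplings of the time-one laws. A subscript $j$ denotes evaluation at $(u_j,v_j)$. By (16) and Proposition 6,

$$Z_j=\|u_j-v_j\|^\alpha\exp\Big(-\sum_{i<j}\lambda_i\Big)$$

is a supermartingale.

By (10), $1+M_j\le e^{-\gamma j}M_0+\Xi_j$, where the variables $\Xi_j\ge1$ have exponential tails. These tails are uniform in $j$, in the data, and in $K$ and $\delta$.

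Let $b_j$ be the indicator that $(u_j,v_j)$ is not good. Then

$$\sum_{j<n}\lambda_j\le-\kappa n+C_2\sum_{j<n}\Xi_jb_j+C_2M_0 .$$

Set $D=(C_2+1)/(1-e^{-\gamma})$ and $\ell(u,v)=\|u-v\|^\alpha e^{DM(u,v)}$. For $n\ge1$ we obtain

$$\ell_n\le Z_ne^{DM_0}\,e^{Y-M_0},\qquad Y=-\kappa n+C_2\sum_{j<n}\Xi_jb_j+D\,\Xi_n.\tag{19}$$

### Step 2: negative drift

By Cauchy–Schwarz,

$$\mathbb EY\le-\kappa n+C_3\sum_{j<n}\mathbb P(b_j=1)^{1/2}+C_3,$$

where $C_3$ does not depend on $K$ or $\delta$. Fix $\varepsilon$ so that $C_3\varepsilon^{1/2}\le\kappa/2$. This fixes $K$ and $\delta$.

Lemma 4, together with the trivial bound $1$ for small $j$, gives

$$\sum_{j<n}\mathbb P\big(\operatorname{dist}(u_j,K)>\delta\big)^{1/2}\le n\varepsilon^{1/2}+C\log(2+M_0).$$

Therefore, with $C_4$ independent of $n$ and of the data,

$$\mathbb EY-M_0\le-\frac{\kappa n}2+C_4+C_3\sum_{j<n}\mathbb P\big(\|u_j-v_j\|>\delta\big)^{1/2}.$$

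Fix $n$ with $-\kappa n/2+C_4\le-3$. For $j<n$,

$$\|u_j-v_j\|^\alpha\le Z_je^{DM_0}\exp\Big(C_2\sum_{i<n}\Xi_i\Big),\qquad\mathbb E\,Z_je^{DM_0}\le\ell_0 .$$

So the remaining probabilities tend to zero uniformly as $\ell_0\to0$. Hence there is $\ell_*>0$ such that $\mathbb EY-M_0\le-2$ whenever $\ell_0\le\ell_*$.

The variable $|Y|$ has exponential tails, uniformly in the data. Thus $\log\mathbb Ee^{sY}\le s\,\mathbb EY+Cs^2$ for small $s>0$. For all sufficiently small $s$, it follows that $\mathbb Ee^{s(Y-M_0)}\le e^{-s}$ whenever $\ell_0\le\ell_*$.

Put $\theta=s/(1+s)$. Hölder's inequality in (19) gives

$$\mathbb E\,\ell_n^\theta\le e^{-\theta}\ell_0^\theta\qquad\text{whenever }\ell_0\le\ell_* .$$

Let $d=\min\{1,(\ell/\ell_*)^\theta\}$. Then $P_n$ never increases $\mathcal W_d$. For every positive multiple $T$ of $n$,

$$\mathcal W_d\big(P_T(u,\cdot),P_T(v,\cdot)\big)\le e^{-\theta}d(u,v)\qquad\text{if }d(u,v)<1.\tag{20}$$

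### Step 3: the spectral gap

This step is the weak Harris argument of Hairer, Mattingly and Scheutzow [HMS]. Let $\eta=\theta D$ and $V=e^{\eta\|\cdot\|^2}$. If $s$ was chosen small enough, (10) gives

$$P_tV(u)\le C\exp\big(\eta e^{-\gamma t}\|u\|^2\big).\tag{21}$$

In particular, $P_tV\le V/4+K_0$ for all $t\ge1$, with $K_0$ independent of $t$.

Write $U=V(u)+V(v)$. We have $d\le\frac12$ near $(0,0)$. By Lemma 7 and the independent coupling, there are a multiple $T$ of $n$ and $p>0$ such that the left side of (20) is at most $1-p$ whenever $U\le8K_0$.

Put $\varkappa_0=\max\{e^{-\theta},1-p\}$ and $\rho^2=d\cdot(1+\beta U)$. By Cauchy–Schwarz,

$$\mathcal W_\rho\big(P_T(u,\cdot),P_T(v,\cdot)\big)^2\le\mathcal W_d\big(P_T(u,\cdot),P_T(v,\cdot)\big)\,\big(1+\beta(U/4+2K_0)\big).$$

If $d(u,v)<1$ or $U\le8K_0$, the right side is at most $\varkappa_0(1+2\beta K_0)\rho(u,v)^2$. Choose $\beta>0$ so that this factor is less than $1$.

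Otherwise $d(u,v)=1$ and $U>8K_0$, and the right side is at most

$$1+\frac{\beta U}2\le\frac{1+4\beta K_0}{1+8\beta K_0}\,\rho(u,v)^2 .$$

Integrating over a coupling of $\nu$ and $\nu'$ proves (3), with $a=\alpha\theta$ and $C_*=\ell_*^{-\theta}$.

### Step 4: mixing

We have $\rho\ge c\min\{1,\|u-v\|\}$. So (3) and (21) give, in the dual-Lipschitz norm and for all $r\ge0$,

$$\|P_{kT+r}(u,\cdot)-P_{kT}(0,\cdot)\|_{\rm Lip}^*\le C\varkappa^k\exp\big(\eta e^{-\gamma r}\|u\|^2\big).$$

Taking $u=0$ shows that $P_{kT}(0,\cdot)$ is a Cauchy sequence. It converges at rate $\varkappa^k$ to a probability measure $\mu$.

Given $t$, take $k=\lfloor t/2T\rfloor$ and $r=t-kT\ge t/2$. If $e^{-\gamma t/2}\|u\|^2\le1$, the last display gives (2). Otherwise (2) is trivial, provided $c\le\gamma/2$.

By the Feller property $\mu$ is invariant, and by (2) it is the only invariant probability measure. Finally, letting $t\to\infty$ and then $\delta\to0$ in Lemma 4 gives $\mu(H^\infty)\ge1-\varepsilon$ for every $\varepsilon>0$. ∎

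## 8. Admissible profiles

**Lemma 8.** *A function $g\in H^\infty$ is admissible in each of the following cases:*

1. *$g'$ attains its maximum at a single point $x_0$, and $g(x_0)g'''(x_0)\ne0$;*
2. *$g$ is real-analytic with minimal period $2\pi$.*

The first condition is open and dense in $H^\infty$. It can be met by functions supported in any prescribed interval.

*Proof.* *Case 1.* Take $I=(x_0,x_0+\sigma)$ with $\sigma$ small. Then $gg'g''\ne0$ on $I$. Suppose $\Gamma(y)=\Gamma(x)$ with $x\in I$. Then $g'(y)$ is near the maximum, so $y$ is near $x_0$. The sign of $gg''$ places $y$ to the right of $x_0$, where $g'$ is strictly monotone. So $y=x$, and (a) holds.

*Case 2.* Choose a small open interval $\Sigma$ of nonzero regular values in the range of $g'$, avoiding the values of $g'$ at the zeros of $g$. Let $x_1(s),\dots,x_m(s)$ be the analytic inverse branches of $g'$ over $\Sigma$. After shrinking $\Sigma$, each difference $(gg'')(x_i)-(gg'')(x_1)$ vanishes either identically or nowhere.

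Suppose it vanishes identically for some $i\ne1$. We have

$$\frac d{ds}\log|g(x_i)|=\frac{s}{(gg'')(x_i)},\qquad x_i'=\frac{g(x_i)}{(gg'')(x_i)}.$$

Hence $g(x_i)=\lambda g(x_1)$ and $x_i=\lambda x_1+c$ for constants $\lambda\ne0$ and $c$. By analyticity, $g(\lambda x+c)=\lambda g(x)$ on $\mathbb R$. Comparing supremum norms gives $|\lambda|=1$.

If $\lambda=1$, then $c$ is a period of $g$, so $x_i=x_1$ on $\mathbb T$, a contradiction. Thus $\lambda=-1$ and $g$ is odd about $c/2$. Minimality of the period determines $c$ modulo $2\pi$, so there is at most one such $i$. Therefore $I=x_1(\Sigma)$ satisfies (a) or (b). ∎
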